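\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\cb}{\mathrm{CB}}
\newcommand{\set}[1]{\left\lbrace #1\right\rbrace}
\newcommand{\emb}{\sqsubseteq}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pos}{pos}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{\bf Homeomorphism of countable Polish spaces is a complete analytic equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
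\maketitle

\begin{abstract}
A countable compact metrizable space is determined up to homeomorphism by its Cantor-Bendixson rank and one natural number. We show that without compactness the classification problem is as hard as it can be. Homeomorphism of countable metrizable spaces is a complete analytic equivalence relation, even on the closed subsets of a single countable Polish space. We also find exactly where this complexity appears. On the spaces of Cantor-Bendixson rank at most $\alpha$ and $K_\sigma$-rank at most $\beta$, the relation is complete analytic if $\alpha>\omega$ and $\beta>2$, and it is classifiable by countable structures in all other cases. On the spaces with finitely many points of infinite rank it is Borel.
\end{abstract}

\section*{Introduction}
Our subject is the set $F_{\aleph_0}(X)$ of countable members of the Effros Borel space $F(X)$ of a Polish space $X$, and the problem of telling these sets apart up to homeomorphism. For compact sets the problem was solved in 1920 by Mazurkiewicz and Sierpi\'nski \cite{MS}: the Cantor-Bendixson rank and the size of the last non-empty derivative form a complete invariant. They also showed that there are continuum many homeomorphism types once compactness is dropped.

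The loss of compactness affects the rank itself as well. It is a co-analytic rank on $F_{\aleph_0}(X)$ only when $X$ is $\sigma$-compact. Quorning \cite{Q} constructed co-analytic ranks for every $X$, which depend on a presentation of the space. For $\sigma$-compact $X$ she bounded them, up to constants depending on the presentation, in terms of two topological invariants. One is the Cantor-Bendixson rank $|\cdot|_\cb$. The other is the $K_\sigma$-rank $|\cdot|_{K_\sigma}$, which counts how many times the points of local compactness must be deleted before nothing is left. We ask how hard the classification problem remains when these two ranks are bounded.

The usual measure of hardness is Borel reducibility. Homeomorphism of zero-dimensional compact metrizable spaces is bireducible with isomorphism of countable graphs \cite{CG}, and homeomorphism of all compact metrizable spaces is complete among the orbit equivalence relations of Polish groups \cite{Z}. Kulikov \cite{Ku} showed that the relation is still reducible to an orbit equivalence relation for locally compact Polish spaces, but not for $\sigma$-compact ones. The work closest to ours is that of Gao \cite{Gao}. He proved that homeomorphism of countable metrizable spaces lies strictly above graph isomorphism and is not reducible to any orbit equivalence relation. The relation is clearly analytic, but to our knowledge its exact complexity has remained unknown.

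Our first aim is to determine this complexity. An analytic equivalence relation is called complete if every analytic equivalence relation is Borel reducible to it. Examples are bi-embeddability of countable graphs \cite{LR} and isomorphism of separable Banach spaces \cite{FLR}.

\begin{thm}\label{main}
There is a countable Polish space $W$ with $|W|_\cb=\omega+1$ and $|W|_{K_\sigma}=3$ such that homeomorphism on $F(W)$ is a complete analytic equivalence relation. In particular, homeomorphism of countable metrizable spaces is a complete analytic equivalence relation.
\end{thm}

So the countable Polish spaces are strictly harder to classify than all compact metrizable spaces together. It also follows that there is a countable Polish space whose homeomorphic copies form a non-Borel set of subsets of $\Q$.

Our second aim is to locate the point at which the complexity appears. For countable ordinals $\alpha,\beta$, let $\cC_{\alpha,\beta}$ be the set of Polish subspaces $X\subseteq\Q$ with $|X|_\cb\leq\alpha$ and $|X|_{K_\sigma}\leq\beta$. Both ranks in Theorem \ref{main} turn out to be optimal, and we obtain a dichotomy.

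\begin{thm}\label{dich}
For $\alpha,\beta<\omega_1$ the three conditions below are equivalent.
\begin{itemize}
\item[1)] $\alpha>\omega$ and $\beta>2$.
\item[2)] Homeomorphism on $\cC_{\alpha,\beta}$ is a complete analytic equivalence relation.
\item[3)] Homeomorphism on $\cC_{\alpha,\beta}$ is not classifiable by countable structures.
\end{itemize}
\end{thm}

The jump from rank $\omega$ to rank $\omega+1$ is governed by the set $X^{(\omega)}$ of points that survive all finite derivatives.

\begin{thm}\label{trich}
Homeomorphism of subspaces $X\subseteq\Q$ is
\begin{itemize}
\item[1)] smooth on the spaces for which $X^{(\omega)}$ is empty;
\item[2)] Borel, but not Borel reducible to an orbit equivalence relation, on the spaces for which $X^{(\omega)}$ is finite;
\item[3)] complete analytic on the spaces for which $X^{(\omega)}$ is discrete.
\end{itemize}
\end{thm}

To prove Theorem \ref{main} we add a discrete family of marked points to a fixed space and ask whether the space can absorb them. It can do so in two ways. A bounded number of points of each kind can be shifted along a convergent sequence. Any number of them can be placed in an infinite discrete reservoir, provided that the reservoirs in use stay away from certain points $p_0,p_1,\ldots$. The second way requires the choice of a neighbourhood of each $p_i$, that is, of an element of $\N^\N$. This choice supplies the existential quantifier in the definition of an analytic relation.

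Section 1 fixes notation and collects some facts on locally compact countable spaces. Section 2 contains the proof of Theorem \ref{main}. In Section 3 we classify the spaces with finitely many points of infinite rank and prove Theorem \ref{trich}. In Section 4 we classify the spaces of $K_\sigma$-rank at most $2$ and prove Theorem \ref{dich}.

\section{Preliminaries}
We refer to \cite{Kechris} for descriptive set theory. The Cantor space and the Baire space are written $2^\N$ and $\N^\N$, while $\omega^\beta$ always denotes an ordinal. Ordinals carry the order topology.

Let $E,E'$ be binary relations on standard Borel spaces. Then $E$ is \textbf{Borel reducible} to $E'$ if there is a Borel map $g$ with $xEy\iff g(x)E'g(y)$. An equivalence relation is \textbf{smooth} if it is Borel reducible to equality on $2^\N$. It is \textbf{classifiable by countable structures} if it is Borel reducible to isomorphism of the structures with domain $\N$ in some countable language. Smooth relations have this property, and all classes of a relation with this property are Borel \cite[Theorem 15.14]{Kechris}.

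By a \textbf{countable space} we mean a countable metrizable space. Such a space is zero-dimensional and embeds in $\Q$, and it is Polish exactly when it is scattered. We write $X\cong Y$ if $X$ and $Y$ are homeomorphic, and $A\emb X$ if $A$ is homeomorphic to a clopen subset of $X$. Topological sums are denoted by $\sqcup$, and $n\cdot A$ is the sum of $n\leq\aleph_0$ copies of $A$. If every point of a countable space has arbitrarily small clopen neighbourhoods of a certain kind, then the space has a partition into clopen sets of that kind. To get one, cover the points one at a time.

The \textbf{cone} with \textbf{layers} $A_0,A_1,\ldots$ is obtained from $\bigsqcup_kA_k$ by adding a point $p$, the \textbf{vertex}, with basic neighbourhoods $\set{p}\cup\bigcup_{k\geq j}A_k$. If the layers are countable Polish spaces, then so is the cone. A homeomorphism between the complements of the vertices of two cones extends to the vertices if and only if the image and the preimage of each layer meet only finitely many layers.

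The iterated Cantor-Bendixson derivatives of $X$ are denoted by $X^{(\alpha)}$, and the points of $X^{(\alpha)}\setminus X^{(\alpha+1)}$ have \textbf{rank} $\alpha$. As in \cite{Q}, we let $X^*$ be the closed set of points without a compact neighbourhood. For a countable Polish space $X$, the \textbf{Cantor-Bendixson rank} $|X|_\cb$ is the least $\alpha$ with $X^{(\alpha)}=\emptyset$, and the \textbf{$K_\sigma$-rank} $|X|_{K_\sigma}$ is defined in the same way from the iterates of $X\mapsto X^*$. Thus $|X|_{K_\sigma}\leq2$ means that $X^*$ is locally compact.

By the theorem of Mazurkiewicz and Sierpi\'nski \cite{MS}, every non-empty compact countable space is homeomorphic to a successor ordinal. We need some standard consequences.

\begin{lem}\label{lc}\leavevmode
\begin{itemize}
\item[1)] Every locally compact countable space is homeomorphic to a countable ordinal. If it is not compact, it has the form $C\sqcup\omega^\beta$ with $C$ compact and $1\leq\beta<\omega_1$.
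\item[2)] Every sequence of locally compact countable spaces has a subsequence $(A_n)_n$ with $A_n\emb A_{n+1}$ for all $n$.
\item[3)] If $\omega^\beta$ is the union of two clopen sets, then one of them is homeomorphic to $\omega^\beta$.
\end{itemize}
\end{lem}
\begin{proof}
A closed subset of an ordinal is homeomorphic to its order type, and the ordinal sum of a sequence of successor ordinals is homeomorphic to their topological sum. Now 1) follows by partitioning the space into compact open sets, and writing a limit ordinal as $(\eta+1)+\omega^\beta$.

Successor ordinals $\xi\leq\eta$ satisfy $\xi\emb\eta$. If $1\leq\beta\leq\gamma<\omega_1$, we can write $\omega^\beta=\sum_k\xi_k$ and $\omega^\gamma=\sum_k\eta_k$ with successor ordinals $\xi_k\leq\eta_k$, so $\omega^\beta\emb\omega^\gamma$. Since every sequence of ordinals has a non-decreasing subsequence, 2) follows from 1). Finally, 3) holds because $\omega^\beta$ is not the union of two sets of smaller order type.
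\end{proof}

We code countable spaces by the elements of $P(\Q)=2^\Q$. Homeomorphism is an analytic relation on $P(\Q)$, since continuity of a map between subsets of $\Q$ is a Borel condition. Fix a countable Boolean algebra $\cB$ of clopen subsets of $\Q$ which is a base. If $K\subseteq U\subseteq X\subseteq\Q$, where $K$ is compact and $U$ is open in $X$, then $K\subseteq B\cap X\subseteq U$ for some $B\in\cB$. The Cantor-Bendixson derivative is a Borel map on $P(\Q)$, so
\[\cC_\alpha=\set{X\subseteq\Q\mid X^{(\alpha)}=\emptyset}\]
is Borel for each $\alpha<\omega_1$.

\begin{lem}\label{borel}
Let $\alpha,\beta<\omega_1$. The compact members of $\cC_\alpha$ form a Borel set, the map $X\mapsto X^*$ is Borel on $\cC_\alpha$, and $\cC_{\alpha,\beta}$ is Borel. Every homeomorphism invariant subset of $\cC_{\alpha,1}$ is Borel.
\end{lem}
\begin{proof}
An ordinal with empty $\alpha$-th derivative is at most $\omega^\alpha$. Hence the set $\cC_{\alpha,1}$ of locally compact members of $\cC_\alpha$ consists of countably many homeomorphism classes, each of them analytic. In particular, compactness is analytic on $\cC_\alpha$. So is non-compactness, being witnessed by an infinite closed discrete set. By Souslin's Theorem both are Borel. A point $x\in X$ lies in $X^*$ if and only if $B\cap X$ is non-compact whenever $x\in B\in\cB$. So $X\mapsto X^*$ and its iterates are Borel on $\cC_\alpha$, and $\cC_{\alpha,\beta}$ is Borel. An invariant subset of $\cC_{\alpha,1}$ and its complement in $\cC_{\alpha,1}$ are both analytic, which gives the last statement.
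\end{proof}

\section{The construction}
We first describe a complete analytic quasi-order on sequences of natural numbers, and then realize it by countable Polish spaces. Let
\[T=\bigcup_{n\geq1}(\N^n\times2^n),\]
and for $m\in\N^\N$ let
\[T_m=\set{(s,u)\in T\mid s(i)\geq m(i)\text{ for all }i<|s|},\]
where $|s|$ is the length of $s$. For $a,b\in\N^T$ define
\[a\preceq b\iff(\exists m\in\N^\N)(\exists N\in\N)(\forall t\in T_m)\ a(t)\leq b(t)+N.\]
Since $T_m\cap T_{m'}=T_{\max(m,m')}$, this is a quasi-order.

The proof of the next proposition combines two known ideas. Making the witnesses of an analytic relation monotone is part of the normal form of Louveau and Rosendal \cite{LR}. Recording distances in finite approximations is how Rosendal \cite{R} treats $K_\sigma$ relations.

\begin{prop}\label{comb}
For every analytic quasi-order $R$ on $2^\N$ there is a continuous map $x\mapsto a_x$ from $2^\N$ to $\N^T$ such that $xRy\iff a_x\preceq a_y$.
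\end{prop}
\begin{proof}
Let $R$ be the projection of a closed set $C\subseteq2^\N\times2^\N\times\N^\N$. For $s\in\N^n$, let $G_s$ be the directed graph on $2^n$ whose edges are the pairs $(x|n,y|n)$, where $(x,y,z)\in C$ and $z(i)\leq s(i)$ for all $i<n$. Let $d_s(u,v)$ be the length of a shortest directed path from $u$ to $v$ in $G_s$ if there is a path of length less than $n$, and let $d_s(u,v)=n$ otherwise. Put
\[a_x(s,u)=d_s(x|n,u)\qquad\text{for }(s,u)\in\N^n\times2^n.\]
This depends continuously on $x$.

Suppose $xRy$, and take $m$ with $(x,y,m)\in C$. If $(s,u)\in T_m$ and $n=|s|$, then $(x|n,y|n)$ is an edge of $G_s$. Hence $a_x(s,u)\leq a_y(s,u)+1$, and so $a_x\preceq a_y$.

Conversely, suppose $a_x\leq a_y+N$ on $T_m$. For $n>N$, evaluation at $(m|n,y|n)$ gives $d_{m|n}(x|n,y|n)\leq N<n$. So there is $l\leq N$ such that, for infinitely many $n$, the graph $G_{m|n}$ has a path of length $l$ from $x|n$ to $y|n$. If $l=0$, then $x=y$. Otherwise we get, for these $n$, triples $(x^n_j,y^n_j,z^n_j)\in C$ for $j<l$ with
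\[x^n_0|n=x|n,\qquad y^n_j|n=x^n_{j+1}|n\quad(j<l-1),\qquad y^n_{l-1}|n=y|n,\]
and with $z^n_j(i)\leq m(i)$ for $i<n$. By the last condition we can pass to a subsequence along which all $l$ triples converge. The limits $(x_j,y_j,z_j)$ lie in $C$ and satisfy $x_0=x$, $y_j=x_{j+1}$ and $y_{l-1}=y$. As $R$ is transitive, $xRy$.
\end{proof}

We turn to the spaces. For $n\geq1$, let $L_n$ be the cone all of whose layers are copies of the ordinal $\omega^n$. These layers are locally compact but not compact, and the ranks of their points are $0,\ldots,n-1$. So the vertex of $L_n$ has rank $n$ and is the only point of $L_n^*$.

Fix an injection $\rho\colon T\sqcup\N\to\N\setminus\set{0}$, and put $M_j=L_{\rho(j)}$ for $j\in T\sqcup\N$. We say that a point $x$ of a space $X$ has \textbf{label} $j$ if $x\in X^*$ and $x$ has rank $\rho(j)$. Labels are preserved by open embeddings. Define the following spaces.
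\begin{itemize}
\item $Q$ is the cone with vertex $q$ all of whose layers are $\bigsqcup_{t\in T}M_t$.
\item For $i\in\N$, the space $P_i$ is the cone with vertex $p_i$ whose $k$-th layer is
\[M_i\sqcup\bigsqcup\set{\aleph_0\cdot M_t\mid t=(s,u)\in T,\ i<|s|,\ s(i)=k}.\]
\item $D=\bigsqcup_{t\in T}\aleph_0\cdot M_t$. For $a\in\N^T$, the set $D_a\subseteq D$ consists of the first $a(t)$ copies of $M_t$ for each $t$.
\end{itemize}
Finally let
\[W=Q\sqcup\bigsqcup_{i\in\N}P_i\sqcup D\qquad\text{and}\qquad W_a=Q\sqcup\bigsqcup_{i\in\N}P_i\sqcup D_a.\]
Then $W$ is a countable Polish space, each $W_a$ is clopen in $W$, and $a\mapsto W_a$ is a Borel map into $F(W)$.

Every layer of $Q$ and of $P_i$ contains points of arbitrarily large finite rank. Hence $W^{(\omega)}=\set{q,p_0,p_1,\ldots}$. This set is discrete, so $|W|_\cb=\omega+1$. The labelled points of $W$ are exactly the vertices of the displayed copies of the spaces $M_j$, and $W^*$ consists of these points and $W^{(\omega)}$. Each layer of $Q$ or $P_i$ meets $W^*$ in an infinite closed discrete set. Therefore $W^{**}=W^{(\omega)}$ and $|W|_{K_\sigma}=3$.

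\begin{lem}\label{nec}
If there is an open embedding $h\colon W_a\to W_b$, then $a\preceq b$.
\end{lem}
\begin{proof}
In both spaces, $p_i$ is the unique accumulation point of the points with label $i$. For $t\in T$, the points with label $t$ in $P_i$ lie in at most one layer, where they form a closed discrete set. So $q$ is the unique accumulation point of the points with label $t$. It follows that $h$ fixes $q$ and every $p_i$.

Thus $O=h(W_a\setminus D_a)$ is an open set containing these points. Choose $N\in\N$ and $m\in\N^\N$ such that $O$ contains the $k$-th layer of $Q$ for all $k\geq N$, and the $k$-th layer of $P_i$ for all $i$ and all $k\geq m(i)$.

Let $t=(s,u)\in T_m$. A point of $P_i$ with label $t$ lies in layer $s(i)\geq m(i)$, and hence in $O$. So $W_b\setminus O$ has at most $b(t)+N$ points with label $t$, namely those in $D_b$ and those in the first $N$ layers of $Q$. As $h(D_a)\subseteq W_b\setminus O$ contains $a(t)$ such points, we get $a(t)\leq b(t)+N$.
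\end{proof}

\begin{lem}\label{suff}
If $a\preceq b$ and $b\preceq a$, then $W_a\cong W_b$.
\end{lem}
\begin{proof}
Choose $m$ and $N$ such that $|a(t)-b(t)|\leq N$ for all $t\in T_m$. For each $t=(s,u)\in T$ we match the copies of $M_t$ in $W_a$ with those in $W_b$.

Suppose $t\in T_m$. List the copies of $M_t$ in $D_a$, followed by those in $Q$ in the order of the layers. Do the same with $D_b$ and $Q$, and match the two lists term by term. For $k\geq N$, the copy in layer $k$ of $Q$ is then sent to layer $k+a(t)-b(t)\geq k-N$ of $Q$.

Suppose $t\notin T_m$. Choose $i<|s|$ with $s(i)<m(i)$. There are $\aleph_0$ copies of $M_t$ in the union of $D_a$ and layer $s(i)$ of $P_i$, and the same holds with $D_b$ in place of $D_a$. Match these two families by any bijection.

Let $h\colon W_a\to W_b$ carry each of the copies above identically onto its partner, and let it fix all other points. Then $h$ is a bijection, and it is a homeomorphism off $\set{q,p_0,p_1,\ldots}$ because the copies are open. It is the identity on the layers $k\geq m(i)$ of $P_i$, so $h$ and $h^{-1}$ are continuous at $p_i$. For every $j$, both maps send the layers $k\geq j+N$ of $Q$ into the layers $k\geq j$ of $Q$. So they are continuous at $q$ as well.
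\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Homeomorphism on $F(W)$ is analytic, since $W$ is countable. Every analytic equivalence relation is Borel reducible to one on $2^\N$, so let $E$ be an analytic equivalence relation on $2^\N$. With $a_x$ as in Proposition \ref{comb}, Lemmas \ref{nec} and \ref{suff} give
\[xEy\iff a_x\preceq a_y\text{ and }a_y\preceq a_x\iff W_{a_x}\cong W_{a_y}.\]
After embedding $W$ in $\Q$, the same map is a Borel reduction of $E$ to homeomorphism on $\cC_{\omega+1,3}\subseteq P(\Q)$.
\end{proof}

\begin{cor}\label{cons}\leavevmode
\begin{itemize}
\item[1)] Some countable Polish space has a non-Borel homeomorphism class in $P(\Q)$.
\item[2)] Embeddability as an open subset and embeddability as a clopen subset are complete analytic quasi-orders on $F(W)$.
\item[3)] Homeomorphism of subsets of the ordinal $\omega^{\omega+2}$ is a complete analytic equivalence relation.
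\end{itemize}
\end{cor}
\begin{proof}
For 1), apply the theorem to an analytic equivalence relation with a non-Borel class. For 2), note that $a\preceq b$ implies $W_a\emb W_{\max(a,b)}\cong W_b$ by Lemma \ref{suff}, and use Lemma \ref{nec} and Proposition \ref{comb}. For 3), note that $L_n$ embeds in $\omega^{n+1}+1$. So $D$ and all layers of $Q$ and $P_i$ embed in $\omega^\omega$, the cones $Q$ and $P_i$ embed in $\omega^{\omega+1}+1$, and $W$ embeds in $\omega^{\omega+2}$.
\end{proof}

The next corollary shows that no $\sigma$-compact Polish space has a harder homeomorphism problem for closed sets than $W$. Its second part applies in particular to the ranks constructed in \cite{Q}.

\begin{cor}
Let $X$ be a Polish space.
\begin{itemize}
\item[1)] If $X$ is $\sigma$-compact, then homeomorphism on $F(X)$ is Borel reducible to homeomorphism on $F(W)$.
\item[2)] If $X$ is not $\sigma$-compact and $\phi\colon F_{\aleph_0}(X)\to\omega_1$ is a co-analytic rank, then for some $\alpha<\omega_1$ homeomorphism on the Borel set $\set{F\mid\phi(F)\leq\alpha}$ is complete analytic.
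\end{itemize}
\end{cor}
\begin{proof}
For 1) it is enough to see that the relation is analytic. Write $X=\bigcup_nK_n$ with $K_n$ compact, and fix a compatible metric $d$. Then $F\cong F'$ if and only if there are compact sets $G_n\subseteq F\times F'$ with two properties. First, the first projection of $G_{2n}$ is $F\cap K_n$ and the second projection of $G_{2n+1}$ is $F'\cap K_n$. Second, for all $n$ and all rational $\epsilon>0$ there is a rational $\delta>0$ such that
\[\min\set{d(x,x'),d(y,y')}<\delta\implies\max\set{d(x,x'),d(y,y')}\leq\epsilon\]
for all $k$, all $(x,y)\in G_n$ and all $(x',y')\in G_k$. Indeed, these conditions make $\bigcup_nG_n$ the graph of a homeomorphism, and the corresponding restrictions of any homeomorphism satisfy them by compactness. The conditions are Borel in $F$, $F'$ and $(G_n)_n$.

For 2), the space $W$ embeds as a closed set in $\N^\N$, and $\N^\N$ embeds as a closed set in $X$ \cite[Theorems 7.8 and 7.10]{Kechris}. So $F(W)$ is a Borel subset of $F_{\aleph_0}(X)$, and $\phi$ is bounded on it by the Boundedness Theorem \cite[Theorem 35.23]{Kechris}. Homeomorphism is analytic on every Borel subset of $F_{\aleph_0}(X)$, because the members of such a set can be enumerated in a Borel way by the Lusin-Novikov Theorem \cite[Theorem 18.10]{Kechris}.
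\end{proof}

\section{Dependence on the Cantor-Bendixson rank}
The space $W$ has infinitely many points of rank $\omega$. Here we show that this cannot be avoided. We begin with complete invariants for the spaces in which all points have finite rank, and then allow finitely many exceptions.

\subsection{Points of finite rank}
Two points of countable spaces have the same \textbf{type} if some homeomorphism between open neighbourhoods takes one to the other. Let $\Theta$ be the set of types of points of finite rank, and let $X[\tau]$ be the set of points of type $\tau$ in $X$. The first lemma is of a familiar kind; compare \cite{Gi,PW} and, for $P$-spaces, \cite[Lemma 9]{BKP}.

\begin{lem}\label{types}
For each $n\in\N$ there are finitely many types of rank $n$. For each $\tau\in\Theta$ there is a countable space $N_\tau$ with a unique point of maximal rank, called its \textbf{centre}, such that every point $x$ of type $\tau$ has arbitrarily small clopen neighbourhoods that are copies of $N_\tau$ with centre $x$.
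\end{lem}

A clopen copy of $N_\tau$ will be called a \textbf{$\tau$-block}.

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Let $x$ have rank $n\geq1$. Take a clopen neighbourhood of $x$ in which all other points have smaller rank, and view it as a cone with vertex $x$. Partition each layer into blocks. For each of the finitely many types $\tau$ of rank less than $n$, put $e(\tau)=0$ if only finitely many layers have a $\tau$-block in their partition. Put $e(\tau)=\aleph_0$ if infinitely many layers have infinitely many, and $e(\tau)=1$ in the remaining case. Let $N$ be the cone all of whose layers are $\bigsqcup_\tau e(\tau)\cdot N_\tau$.

Let $U_j$ consist of $x$ and the layers $k\geq j$. For large $j$, each of these layers has no $\tau$-block when $e(\tau)=0$, and finitely many when $e(\tau)=1$. We claim that then $U_j\cong N$. If $e(\tau)=1$, match the $\tau$-blocks of $U_j$ with the summands $N_\tau$ of $N$ by any bijection. If $e(\tau)=\aleph_0$, divide the layers of $U_j$ into consecutive finite groups, each having infinitely many $\tau$-blocks, and match those of the $k$-th group with the summands $N_\tau$ in the $k$-th layer of $N$. Since only finitely many types are involved, the image and the preimage of each layer meet finitely many layers. This proves the claim.

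The type of $x$ is thus determined by $e$, for which there are finitely many possibilities. Moreover $x$, and hence every point of the same type, has arbitrarily small clopen neighbourhoods that are copies of $N$ centred at that point.
\end{proof}

Write $\tau<\sigma$ if $\tau\neq\sigma$ and $N_\sigma[\tau]\neq\emptyset$. For each $\sigma$ there are finitely many such $\tau$. A point of type $\sigma$ in $X$ is an accumulation point of $X[\tau]$ if and only if $\tau<\sigma$.

\begin{lem}\label{absorb}
If $\tau<\sigma$, then $N_\sigma\cong N_\sigma\sqcup N_\tau$. If moreover $N_\sigma[\tau]$ is not relatively compact in $N_\sigma$, then $N_\sigma\cong N_\sigma\sqcup\aleph_0\cdot N_\tau$.
\end{lem}
\begin{proof}
Let $A=N_\tau$ in the first case and $A=\aleph_0\cdot N_\tau$ in the second. Then $N_\sigma$ contains a clopen copy of $A$ that misses the centre $x$. In the second case we get it by surrounding the points of an infinite closed discrete set of points of type $\tau$ with disjoint $\tau$-blocks whose diameters tend to $0$. Since $x$ is the centre of arbitrarily small $\sigma$-blocks, there are disjoint clopen copies $A_0,A_1,\ldots$ of $A$ that miss $x$ and converge to $x$. Moving each $A_k$ onto $A_{k+1}$ and fixing all other points gives $N_\sigma\cong N_\sigma\setminus A_0$.
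\end{proof}

Let $\M=\N\cup\set{\kk,\infty}$, ordered by $0<1<\cdots<\kk<\infty$. We extend addition from $\N$ by letting a sum be the larger term whenever one of the terms is $\kk$ or $\infty$. For $X\in\cC_\omega$ define $\nu_X\colon\Theta\to\M$ by
\[\nu_X(\tau)=\begin{cases}|X[\tau]|&\text{if $X[\tau]$ is finite,}\\ \kk&\text{if $X[\tau]$ is infinite and relatively compact in $X$,}\\ \infty&\text{otherwise.}\end{cases}\]
Then $\nu_{X\sqcup Y}=\nu_X+\nu_Y$, so $X\emb Y$ implies $\nu_X\leq\nu_Y$. We say that a cardinal $n$ \textbf{fits} $\mu\in\M$ if $n=\mu\in\N$, or $n$ is finite and $\mu=\kk$, or $n=\aleph_0$ and $\mu=\infty$.

\begin{prop}\label{normal}
Let $X\in\cC_\omega$, and suppose that $n(\tau)$ fits $\nu_X(\tau)$ for every $\tau\in\Theta$. Then $X\cong\bigsqcup_{\tau}n(\tau)\cdot N_\tau$.
\end{prop}
\begin{proof}
We first find one such function for which the conclusion holds. Partition $X$ into blocks. By Lemma \ref{absorb} we can split each $\sigma$-block into a $\sigma$-block together with, for every $\tau<\sigma$, one $\tau$-block if $N_\sigma[\tau]$ is relatively compact and $\aleph_0$ of them otherwise. Let $n_0(\tau)$ be the number of $\tau$-blocks in the refined partition.

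If $\nu_X(\tau)=\infty$, then $X[\tau]$ meets infinitely many of the original blocks, or its trace on one of them is not relatively compact. In both cases $n_0(\tau)=\aleph_0$. If $\nu_X(\tau)\leq\kk$, then $n_0(\tau)$ is finite, as the centres form a closed discrete set. If $\nu_X(\tau)\in\N$, then $X[\tau]$ has no accumulation point, so all its points are centres. Hence $n_0(\tau)$ fits $\nu_X(\tau)$ for all $\tau$.

Let $S=\set{\tau\mid\nu_X(\tau)=\kk}$. The functions $n$ and $n_0$ agree outside $S$. Put $Z=\bigsqcup_{\tau\notin S}n(\tau)\cdot N_\tau$. It suffices to show that
\[Z\cong Z\sqcup\bigsqcup_{\tau\in S}n'(\tau)\cdot N_\tau\qquad\text{for every }n'\colon S\to\N.\]
Let $\tau\in S$. The closure $K$ of $X[\tau]$ is compact and misses $X^{(\omega)}$, so it has a point whose rank in $X$ is maximal. Let $\sigma$ be the type of this point. Since $X[\tau]$ has an accumulation point, we have $\tau<\sigma$, and therefore $X[\sigma]\subseteq K$. By maximality $X[\sigma]$ has no accumulation point in $K$, so it is finite. Thus $Z$ has a summand $N_\sigma$, and we assign $\tau$ to one such summand. Each summand receives finitely many $\tau$, and absorbs the corresponding spaces $n'(\tau)\cdot N_\tau$ by Lemma \ref{absorb}.
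\end{proof}

\begin{thm}\label{smooth}
For $X,Y\in\cC_\omega$ we have $X\cong Y$ if and only if $\nu_X=\nu_Y$. The map $X\mapsto\nu_X$ from $\cC_\omega$ to $\M^\Theta$ is Borel, so homeomorphism on $\cC_\omega$ is smooth.
\end{thm}
\begin{proof}
The first statement follows from Proposition \ref{normal}. For each $\tau$, the set of pairs $(X,x)$ with $x\in X[\tau]$ is analytic. Finitely many of these sets partition the Borel set of pairs in which $x$ has rank $n$, so they are Borel. Hence $X[\tau]$ and its closure in $X$ are Borel functions of $X$, and Lemma \ref{borel} finishes the proof.
\end{proof}

\subsection{Finitely many points of infinite rank}
When there are points of infinite rank, a homeomorphism has to match the blocks while controlling their distance to these points. This is a marriage problem, and we need a version of Hall's Theorem with weights in $\M$. For a set $F$ of vertices in a graph, $\Gamma(F)$ denotes the set of neighbours of members of $F$.

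\begin{lem}\label{hall}
Let $\mu$ assign a weight in $\M$ to each vertex of a countable, locally finite bipartite graph. Suppose that $\mu(F)\leq\mu(\Gamma(F))$ for every finite set $F$ contained in one of the two sides, where the weight of a set is the sum of the weights of its members. Then one can assign cardinals to the edges so that their sum at each vertex $v$ fits $\mu(v)$.
\end{lem}
\begin{proof}
Call $v$ light if $\mu(v)\in\N$, and heavy otherwise. Replace a light vertex $v$ by $\mu(v)$ copies. Replace a heavy vertex by as many copies as the total weight of its light neighbours. Join two copies if the originals are joined. The new graph is locally finite. Let $A$ and $B$ be the sets of copies of light vertices on its two sides.

Let $F$ be a finite set of light vertices on one side, and let $F_1$ consist of those with a heavy neighbour. The heavy vertices in $\Gamma(F_1)$ have at least $\mu(F_1)$ copies. The vertices in $\Gamma(F\setminus F_1)$ are light and have at least $\mu(F\setminus F_1)$ copies. So every finite subset of $A$ or of $B$ has at least as many neighbours as elements. By Hall's Theorem for families of finite sets \cite{H}, there are a matching $H_A$ covering $A$ and a matching $H_B$ covering $B$.

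We combine them by the usual Schr\"oder-Bernstein argument. Each component of $H_A\cup H_B$ is a path or a cycle, and on it one of the two matchings covers all vertices from $A\cup B$. Otherwise the component would be an alternating path from a vertex of $A$ missed by $H_B$ to a vertex of $B$ missed by $H_A$. Such a path has even length although its ends lie on different sides, which is impossible. So a single matching covers $A\cup B$.

Assign to each original edge the number of its copies in this matching. The sums are then correct at the light vertices and finite at the heavy ones. Finally, change the value to $\aleph_0$ on every edge joining two vertices of weight $\infty$. By the hypothesis for singletons, each vertex of weight $\infty$ lies on such an edge.
\end{proof}

Fix $r\geq1$. Let $I$ be the set of $v\in\N^r$ with at most one non-zero coordinate, viewed as a tree made of $r$ rays that meet at the origin. For $\bar l\in\N^r$, $i<r$ and $k,l\in\N$ put
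\[C(\bar l)=\set{v\in I\mid v_j\leq l_j\text{ for all }j<r},\qquad R_i(k,l)=\set{v\in I\mid k<v_i\leq l}.\]
A \textbf{modulus} is a non-decreasing map $f\colon\N\to\N$ with $f(k)\geq k$. We apply it to tuples coordinatewise. Write $v\sim_fw$ if $v_i\leq f(w_i)$ and $w_i\leq f(v_i)$ for all $i<r$.

For each tuple $\bar p$ of $r$ distinct rationals, fix decreasing neighbourhood bases $(U^i_k)_{k\in\N}$ at the points $p_i$, taken from $\cB$, with the sets $U^i_0$ pairwise disjoint. Suppose $X\subseteq\Q$ and $\bar p$ enumerates $X^{(\omega)}$. For $x\in X\setminus X^{(\omega)}$ define $\pos(x)\in I$ by letting its $i$-th coordinate be the number of $k$ with $x\in U^i_k$. For finite $F\subseteq I$, the set $X(F)=\pos^{-1}(F)$ is clopen in $X$ and belongs to $\cC_\omega$.

\begin{prop}\label{criterion}
Let $\bar p,\bar q\in\Q^r$ enumerate $X^{(\omega)}$ and $Y^{(\omega)}$ without repetition. There is a homeomorphism from $X$ to $Y$ taking $\bar p$ to $\bar q$ if and only if, for some modulus $f$, the inequalities
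\begin{align}
\nu_{X(C(\bar l))}&\leq\nu_{Y(C(f(\bar l)))}&&\text{for all }\bar l\in\N^r,\label{h1}\\
\nu_{X(R_i(f(k),l))}&\leq\nu_{Y(R_i(k,f(l)))}&&\text{for all }i<r\text{ and }k,l\in\N\label{h2}
\end{align}
hold, and also hold with $X$ and $Y$ interchanged.
\end{prop}
\begin{proof}
A homeomorphism $h\colon X\setminus X^{(\omega)}\to Y\setminus Y^{(\omega)}$ extends to a homeomorphism taking $\bar p$ to $\bar q$ exactly when there is a modulus $f$ with $\pos(x)\sim_f\pos(h(x))$ for all $x$. In that case $h$ maps each set on the left of \eqref{h1} or \eqref{h2} onto a clopen subset of the set on the right, and likewise for $h^{-1}$. So the inequalities are necessary.

Now assume they hold. Consider the locally finite bipartite graph given by $\sim_f$ between two copies of $I$. We claim that
\begin{equation}\label{h3}
\nu_{X(F)}\leq\nu_{Y(\Gamma(F))}\qquad\text{for all finite }F\subseteq I.
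\end{equation}
If all coordinates of $v$ are at most $f(0)$, then $\Gamma(\set{v})=C(f(v))$. If $v_i>f(0)$, then $\Gamma(\set{v})=R_i(k_v,f(v_i))$, where $k_v$ is the largest $k$ with $f(k)<v_i$. In both cases $\Gamma(\set{v})$ is a connected subset of the tree $I$. By additivity of $\nu$ we may assume that $F$ is non-empty and cannot be divided into two non-empty parts with disjoint sets of neighbours. Then $\Gamma(F)$ is connected too. Let $l_i=\max_{v\in F}v_i$. If $\Gamma(F)$ contains the origin, then $\Gamma(F)=C(f(\bar l))$ and $F\subseteq C(\bar l)$, so \eqref{h3} follows from \eqref{h1}. Otherwise $F$ and $\Gamma(F)$ lie on a single ray $i$. With $k=\min_{v\in F}k_v$ we then have $\Gamma(F)=R_i(k,f(l_i))$ and $F\subseteq R_i(f(k),l_i)$, so \eqref{h3} follows from \eqref{h2}.

The claim also holds with $X$ and $Y$ interchanged. For each $\tau\in\Theta$ we may therefore apply Lemma \ref{hall} to the weights $\nu_{X(\set{v})}(\tau)$ and $\nu_{Y(\set{w})}(\tau)$. Let $n_\tau(v,w)$ be the resulting cardinals, and put $Z_{v,w}=\bigsqcup_\tau n_\tau(v,w)\cdot N_\tau$ for $v\sim_fw$. Proposition \ref{normal} gives
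\[X(\set{v})\cong\bigsqcup_{w\sim_fv}Z_{v,w}\qquad\text{and}\qquad Y(\set{w})\cong\bigsqcup_{v\sim_fw}Z_{v,w}\]
for all $v,w\in I$. Matching the two copies of each $Z_{v,w}$ yields a homeomorphism $h\colon X\setminus X^{(\omega)}\to Y\setminus Y^{(\omega)}$ with $\pos(x)\sim_f\pos(h(x))$ for all $x$.
\end{proof}

The criterion still contains a quantifier over $\N^\N$. But each inequality involves a bounded number of values of $f$, whereas the condition $t\in T_m$ in Section 2 involves arbitrarily many values of $m$. This difference lets us remove the quantifier.

\begin{lem}\label{quant}
Let $\Phi(\bar l,\bar l')$ be a relation on $\N^n\times\N^n$ that is preserved when the coordinates of $\bar l'$ are increased. There is a modulus $f$ with $\Phi(\bar l,f(\bar l))$ for all $\bar l$ if and only if
\[(\forall l_{\pi(0)})(\exists l'_{\pi(0)})\cdots(\forall l_{\pi(n-1)})(\exists l'_{\pi(n-1)})\ \Phi(\bar l,\bar l')\]
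holds for every permutation $\pi$ of $\set{0,\ldots,n-1}$.
\end{lem}
\begin{proof}
Given $f$, take $l'_i=f(l_i)$. Conversely, fix Skolem functions for the $n!$ statements. Choose a modulus $f$ such that $f(k)$ bounds the finitely many values they take on arguments that are all at most $k$. Given $\bar l$, use a permutation that lists $\bar l$ in non-decreasing order. The witness $l'_i$ then depends only on coordinates that are at most $l_i$, so $l'_i\leq f(l_i)$. Hence $\Phi(\bar l,f(\bar l))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trich}]
Part 1) is Theorem \ref{smooth}, and part 3) was shown in the proof of Theorem \ref{main}.

For part 2), fix $r\geq1$ and $\bar p,\bar q\in\Q^r$. Proposition \ref{criterion} involves $2r+2$ families of inequalities, and each family stays true when $f$ is increased. So it is enough to find a modulus for each family separately. By Lemma \ref{quant} and Theorem \ref{smooth}, this is a Borel condition on $(X,Y)$. There are only countably many choices of $r,\bar p,\bar q$. Together with part 1), this shows that homeomorphism is Borel on the spaces with $X^{(\omega)}$ finite.

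If the spaces $P_i$ are omitted and $T_m$ is replaced by $T$, the proofs of Lemmas \ref{nec} and \ref{suff} show that
\[Q\sqcup D_a\cong Q\sqcup D_b\iff\sup_{t\in T}|a(t)-b(t)|<\infty.\]
These spaces have a single point of infinite rank. By \cite[Proposition 19]{R}, every $K_\sigma$ equivalence relation is Borel reducible to the relation on the right. This includes eventual equality $E_1$ on $(2^\N)^\N$, which is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group \cite{KL}.
\end{proof}

\section{The relation to the $K_\sigma$-rank}
It remains to treat the spaces of $K_\sigma$-rank at most $2$, with no restriction on the Cantor-Bendixson rank. The labels in Section 2 rely on the fact that the spaces $L_n$ are pairwise incomparable under $\emb$. By Lemma \ref{lc} there is no infinite family of this kind among the locally compact countable spaces, and this will allow us to recover $X$ from $X^*$ and some simple additional data.

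\subsection{Invariants for spaces of $K_\sigma$-rank at most two}
We say that a locally compact countable space $A$ \textbf{occurs at} $x\in X^*$ if $A\emb U$ for every clopen neighbourhood $U$ of $x$ in $X$. In this case every clopen subset of $A$ also occurs at $x$. Note that a clopen copy of $A$ in $X$ is always disjoint from $X^*$.

\begin{defi}
A countable space $X$ is \textbf{anchored} if it is empty, or if there are a compatible metric, clopen sets $A_n\subseteq X$ and points $x_n\in X^*$ such that $\bigcup_{n\in\N}A_n=X\setminus X^*$, each $A_n$ occurs at $x_n$, and $\diam(A_n\cup\set{x_n})\to0$.
\end{defi}

If $X$ is anchored, then so is every clopen subset containing $X^*$. A countable sum of anchored spaces is anchored: give the $i$-th summand diameter at most $2^{-i}$, and place different summands at distance $1$.

\begin{lem}\label{anchor}
Let $X$ be a countable space with $X^*$ locally compact. Then $X^*$ has an anchored clopen neighbourhood.
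\end{lem}
\begin{proof}
We can partition $X$ into clopen sets that meet $X^*$ in compact sets. So we may assume that $X^*$ is compact and non-empty. Embed $X$ in $2^\N$ with its usual metric. Let $(A_n)_n$ list the non-empty traces on $X$ of the maximal basic cylinders disjoint from $X^*$. There are infinitely many, since the compact set $X^*$ cannot be open in $X$. They are clopen and locally compact, and both their diameters and their distances to $X^*$ tend to $0$. Put
\[\epsilon_n=\inf\set{\diam(A_n\cup\set{x})\mid x\in X^*\text{ and $A_n$ occurs at }x},\]
where $\inf\emptyset=\infty$.

We claim that $\epsilon_n\to0$. If not, there is a subsequence along which $\epsilon_n$ is bounded away from $0$. By compactness and Lemma \ref{lc} we may assume that along it the sets $A_n$ converge to a point $x\in X^*$ and increase with respect to $\emb$. Then every term of the subsequence occurs at $x$. Hence $\epsilon_n\leq\diam(A_n\cup\set{x})\to0$ along it, a contradiction.

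Removing the finitely many $A_n$ with $\epsilon_n=\infty$ now leaves an anchored clopen neighbourhood of $X^*$.
\end{proof}

The next lemma is proved by the extension method of Knaster and Reichbach \cite{KR}. A homeomorphism $g\colon X^*\to Y^*$ \textbf{preserves occurrence} if, for each $x\in X^*$, the same locally compact spaces occur at $x$ and at $g(x)$.

\begin{lem}\label{extend}
Let $X$ and $Y$ be anchored. Every homeomorphism $g\colon X^*\to Y^*$ that preserves occurrence extends to a homeomorphism from $X$ to $Y$.
\end{lem}
\begin{proof}
We may assume that the spaces are non-empty. Let $(A_n,x_n)_n$ and $(B_n,y_n)_n$ witness that they are anchored. We recursively choose pairwise disjoint clopen sets $C_j\subseteq X$ missing $X^*$, pairwise disjoint clopen sets $C'_j\subseteq Y$ missing $Y^*$, and points $z_j\in X^*$, such that $C_j\cong C'_j$.

For $j=2n$ let $C_j=A_n\setminus\bigcup_{i<j}C_i$ and $z_j=x_n$. Then $C_j$ occurs at $z_j$, and hence at $g(z_j)$. The closed set $\bigcup_{i<j}C'_i$ misses $g(z_j)$. So there is a clopen copy $C'_j$ of $C_j$ that avoids this set and lies within distance $2^{-j}$ of $g(z_j)$. For $j=2n+1$ let $C'_j=B_n\setminus\bigcup_{i<j}C'_i$ and $z_j=g^{-1}(y_n)$, and choose $C_j$ symmetrically.

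The sets $C_j$ cover $X\setminus X^*$, the sets $C'_j$ cover $Y\setminus Y^*$, and
\[\diam(C_j\cup\set{z_j})\to0,\qquad\diam(C'_j\cup\set{g(z_j)})\to0.\]
Extend $g$ to a bijection $h\colon X\to Y$ that maps each $C_j$ homeomorphically onto $C'_j$. Then $h$ is continuous off $X^*$. Suppose that $w_k\in C_{j_k}$ and $w_k\to x\in X^*$. Then $j_k\to\infty$, so $z_{j_k}\to x$. Hence $g(z_{j_k})\to g(x)$, and therefore $h(w_k)\to g(x)$. Thus $h$ is continuous, and by symmetry so is $h^{-1}$.
\end{proof}

\begin{thm}\label{ranktwo}
Let $X,Y$ be countable spaces with $X^*$ and $Y^*$ locally compact. Then $X\cong Y$ if and only if both of the following hold.
\begin{itemize}
\item[1)] Some homeomorphism from $X^*$ to $Y^*$ preserves occurrence.
\item[2)] For every countable ordinal $\xi$ we have $\xi\emb X\iff\xi\emb Y$.
\end{itemize}
\end{thm}
\begin{proof}
The conditions are clearly necessary, so assume they hold. By Lemmas \ref{anchor} and \ref{extend}, $X^*$ and $Y^*$ have clopen neighbourhoods homeomorphic to the same anchored space $U$. If $A\subseteq U$ is clopen and locally compact, then $U\setminus A$ is anchored, and Lemma \ref{extend} applied to the identity of $U^*$ gives $U\setminus A\cong U$. Hence $U\sqcup A\cong U$ for every locally compact $A\emb U$.

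By Lemma \ref{lc} there are least ordinals $\xi,\eta$ with $X\cong U\sqcup\xi$ and $Y\cong U\sqcup\eta$. By 2) we have $\xi\emb U\sqcup\eta$. So $\xi\cong A\sqcup B$, where $A\emb U$ and $B$ is a clopen subset of $\eta$. Let $\eta'\leq\eta$ be the order type of $B$. Then $X\cong U\sqcup A\sqcup B\cong U\sqcup\eta'$, and so $\xi\leq\eta$. By symmetry $\xi=\eta$, and $X\cong Y$.
\end{proof}

\subsection{A characterization of completeness}
To deduce Theorem \ref{dich} we must check that these invariants can be computed in a Borel way.

\begin{lem}\label{embborel}
For all $\alpha,\xi<\omega_1$, the set $\set{X\in\cC_{\alpha,2}\mid\xi\emb X}$ is Borel.
\end{lem}
\begin{proof}
Consider the condition
\begin{itemize}
\item[(a)] there is $B\in\cB$ with $B\cap X^*=\emptyset$ and $\xi\emb B\cap X$.
\end{itemize}
It is Borel by Lemma \ref{borel}, and it implies $\xi\emb X$. If $\xi$ is compact the converse holds too, since every compact open subset of $X$ is the trace of a member of $\cB$.

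Next let $\xi=\omega^\beta$ with $\beta\geq1$, and write $\xi\cong\bigsqcup_k\xi_k$ with compact ordinals $\xi_k$. By the compact case, the following condition is Borel:
\begin{itemize}
\item[(b)] $\xi_k\emb X\setminus B$ for all $k$ and all $B\in\cB$ such that $B\cap X^*$ is compact.
\end{itemize}
We claim that $\xi\emb X$ if and only if (a) or (b) holds.

Assume (b). As $X^*$ is closed and locally compact, we can recursively choose an increasing sequence of sets $B_k\in\cB$ that covers $X$ and has compact traces on $X^*$, together with clopen copies $A_k\subseteq X\cap(B_{k+1}\setminus B_k)$ of $\xi_k$. The family $(A_k)_k$ is disjoint and locally finite in $X$, so its union is a clopen copy of $\xi$.

Conversely, let $A\subseteq X$ be a clopen copy of $\xi$, and suppose that (b) fails for $k$ and $B$. Then $A\setminus B\not\cong\xi$, so $A\cap B\cong\xi$ by Lemma \ref{lc}. The compact set $B\cap X^*$ misses $A$, so it is contained in some $B'\in\cB$ that misses $A$. Now $B\setminus B'$ witnesses (a). This proves the claim.

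In the remaining case $\xi\cong C\sqcup\omega^\beta$ with $C$ compact. By Lemma \ref{lc}, removing a compact open set from $\omega^\beta$ leaves a copy of $\omega^\beta$. Hence $\xi\emb X$ if and only if $C\emb X$ and $\omega^\beta\emb X$.
\end{proof}

\begin{thm}\label{structures}
For every $\alpha<\omega_1$, homeomorphism on $\cC_{\alpha,2}$ is classifiable by countable structures.
\end{thm}
\begin{proof}
To $X\in\cC_{\alpha,2}$ we associate a structure $S(X)$ with three sorts: the points of $X^*$, the compact open subsets of $X^*$, and a copy of $\N$. It carries the membership relation between the first two sorts. For each $\xi\leq\omega^\alpha$ it has a unary predicate. This predicate holds at the points of $X^*$ at which $\xi$ occurs, and it holds at all elements of the third sort if $\xi\emb X$ and at none of them otherwise.

The compact open sets form a base of $X^*$, and every locally compact clopen subset of $X$ is homeomorphic to some $\xi\leq\omega^\alpha$. So Theorem \ref{ranktwo} shows that $X\cong Y$ if and only if $S(X)$ and $S(Y)$ are isomorphic.

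Represent a compact open subset of $X^*$ by the first member of $\cB$, in a fixed enumeration, that has it as its trace. The ordinal $\xi$ occurs at $x$ if and only if $\xi\emb B\cap X$ whenever $x\in B\in\cB$. By Lemmas \ref{borel} and \ref{embborel}, the domain of $S(X)$, as a subset of $\Q\sqcup\cB\sqcup\N$, and all its relations are Borel functions of $X$. Enumerating the domain gives the required reduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
The reduction in the proof of Theorem \ref{main} takes its values in $\cC_{\omega+1,3}$, which gives $1)\Rightarrow2)$. A complete analytic equivalence relation has a non-Borel class, which gives $2)\Rightarrow3)$. Finally, suppose that 1) fails. Then $\cC_{\alpha,\beta}$ is contained in $\cC_\omega$ or in $\cC_{\alpha,2}$, and 3) fails by Theorem \ref{smooth} or Theorem \ref{structures}.
\end{proof}

\end{document}
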